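# Commutators in the diffeomorphism groups of spheres and closed manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every diffeomorphism of $S^n$ isotopic to the identity is a single commutator. The same holds in the identity component of the group of compactly supported diffeomorphisms of $\mathbb R^n$. On any closed manifold of dimension at least three, every diffeomorphism isotopic to the identity is a product of three commutators, and of two in odd dimensions. In particular, $\mathrm{Diff}_0(M)$ is uniformly perfect for every closed four-manifold $M$.

## 1. Introduction

Let $\mathrm{Diff}^r_0(M)$ be the group of $C^r$ diffeomorphisms of $M$ joined to the identity by a compactly supported isotopy. We omit $r$ when $r=\infty$. The *commutator width* $\operatorname{cw}$ of a perfect group is the least $k$ such that every element is a product of $k$ commutators.

A group is *uniformly perfect* if such a $k$ exists, and *bounded* if every conjugation-invariant norm on it is bounded. It is *uniformly simple* if, for some $k$ and every $g\ne1$, each element is a product of at most $k$ conjugates of $g^{\pm1}$.

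### Previous results

Herman's linearization theorem gives $\operatorname{cw}\mathrm{Diff}_0(S^1)\le2$. Burago, Ivanov and Polterovich [BIP] proved the bounds $2$ for $\mathbb R^n$, $4$ for spheres, and $10$ for closed three-manifolds. For closed manifolds, the best general bounds are due to Tsuboi [T1, T2] and Fukui, Rybicki and Yagasaki (see [FRY, Theorems A and II]):

- $4$ in odd dimensions;
- $3$ in dimension $2m$, if there is a handle decomposition without $m$-handles;
- $2k+7$ in dimension $2m\ge6$, where $k$ is the number of $m$-simplices in a triangulation.

Two problems remained open.

1. *Is every element of $\mathrm{Diff}_0(S^n)$ a commutator?* This is asked for $S^1$ and $S^2$ in the problem list [NY, §7], and for all spheres in [BV]. Tsuboi [T3] proved the analogue for homeomorphisms.
2. *Is $\mathrm{Diff}_0(M)$ uniformly perfect and bounded for every closed four-manifold?* This is the remaining dimension of the boundedness problem of [BIP] for closed manifolds. The results above cover only four-manifolds without $2$-handles.

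### New results

**Theorem A.** *Let $n\ge1$, $1\le r\le\infty$ and $r\ne n+1$. In each of the groups $\mathrm{Diff}^r_0(\mathbb R^n)$ and $\mathrm{Diff}^r_0(S^n)$, every element is a commutator.*

**Theorem B.** *Let $M$ be a closed connected smooth manifold of dimension $n\ge3$.*

1. *$\operatorname{cw}\mathrm{Diff}_0(M)\le3$.*
2. *$\operatorname{cw}\mathrm{Diff}_0(M)\le2$ if $n$ is odd, or if $M$ has a Morse function with no critical point of index $n/2$.*
3. *$\mathrm{Diff}_0(M)$ is bounded and uniformly simple.*

Parts 1 and 2 improve all three general bounds above. Part 3 is new in dimension four. Together with [BIP] and the results on surfaces in [BHW, KK, Bö], it shows that for closed connected $M$, *the group $\mathrm{Diff}_0(M)$ is unbounded exactly when $M$ is a surface other than $S^2$.* We do not know whether the constants in Theorem B can be lowered to one.

### Method

O'Farrell and Short [OS] factor a diffeomorphism $f$ of the line by choosing an auxiliary map $A$ that dominates it. Then $A$ and $B=f^{-1}A$ are both fixed point free, so their conjugacy classes are known. We too write $f=AB^{-1}$. This is a commutator if $A$ and $B$ are conjugate, a criterion also used in [T3].

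On a sphere, smooth conjugacy classes have functional moduli, so conjugacy holds only up to an error. We push this error into a sink of $A$. We then cancel it along a finite orbit segment that $A$ and $B$ traverse in opposite directions.

For Theorem B we factor $f$ into two or three maps with displaceable supports. The main tool is a confluence property of finger moves. It is related to the familiar fact in four-dimensional topology that finger moves can be made before Whitney moves.

## 2. Preliminaries

Write $G=\mathrm{Diff}^r_0(M)$, and $G(U)=\mathrm{Diff}^r_0(U)\subset G$ for open $U\subset M$. Put $[a,b]=aba^{-1}b^{-1}$, and write $\sim$ for conjugacy in $G$. We use three standard facts.

**(P)** $G(U)$ is perfect for $r\neq n+1$ [Th, Ma, Ep].

**(E)** Let $U$ be an open ball or $S^n$. Finitely many orientation-preserving germs of diffeomorphisms, with distinct sources and distinct targets, are the germs of one element of $G(U)$. When $n=1$, the sources and targets must be in the same linear or cyclic order. This is the disc theorem.

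**(S)** An element of $\mathrm{Diff}^r_0(S^n)$ that is the identity near $\infty$ lies in $G(\mathbb R^n)$, where $S^n=\mathbb R^n\cup\{\infty\}$.

To recall why (S) holds, compose a given isotopy with rotations so that it fixes $\infty$ and its derivative there is upper triangular with positive diagonal. The endpoints do not change. The germs at $\infty$ now form a loop in a convex set of germs. Contract this loop and apply isotopy extension.

The following identity is well known; see [BIP, §2].

**Lemma 2.1.** *Suppose that $T\in G$ and that the open sets $W,TW,\dots,T^NW$ are pairwise disjoint. Let $a_0,\dots,a_N\in G(W)$ satisfy $a_N\cdots a_0=1$, and put $s=\prod_jT^ja_jT^{-j}$. Then $s=[T^{-1},h]$ for some $h\in G(\bigcup_jT^jW)$. In particular, $Ts\sim T$.*

*Proof.* Put $b_j=a_j\cdots a_0$ and $b_{-1}=1$, and let $h=\prod_{j=0}^NT^jb_{j-1}T^{-j}$. Since $b_N=1$,
$$T^{-1}hTh^{-1}=\prod_{j=0}^NT^jb_jb_{j-1}^{-1}T^{-j}=s.\qquad\square$$

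## 3. Cancelling an error along a reversed orbit

**Proposition 3.1.** *Let $A,B\in G$, $p\in M$, $l\ge0$, $k\ge1$ and $L=l+3k$. Suppose that*

- *the points $p,Bp,\dots,B^Lp$ are distinct;*
- *$A=B^{-1}$ near $B^jp$ for $l+2\le j\le L$.*

*Then there is an open ball $W\ni p$ with the following property. If $B\sim Aw$, where $w$ is a product of $k$ commutators in $G(W)$, then $AB^{-1}$ is a commutator in $G$.*

*Proof.* Choose $W$ so small that the sets $W_j=B^jW$, $0\le j\le L$, are pairwise disjoint and $A=B^{-1}$ on $W_j$ for $l+2\le j\le L$.

Write $w^{-1}=\prod_{i=1}^k[\alpha_i,\beta_i]$ in $G(W)$. Put $a_0=w$, $a_1=\dots=a_l=1$, and
$$(a_L,a_{L-1},\dots,a_{l+1})=\big(\alpha_1,\beta_1,(\beta_1\alpha_1)^{-1},\ \dots,\ \alpha_k,\beta_k,(\beta_k\alpha_k)^{-1}\big).$$
Multiplying in the two opposite orders gives
$$a_La_{L-1}\cdots a_0=1,\qquad a_{l+1}a_{l+2}\cdots a_L=1.\tag{1}$$
Let $s'=\prod_{j=l+1}^LB^ja_jB^{-j}$ and $s=ws'$. By Lemma 2.1 and the first identity in (1), $Bs\sim B$.

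The map $T=Aw$ equals $B^{-1}$ on $W_L,\dots,W_{l+2}$. Hence
$$s'=\prod_{i=0}^{3k-1}T^i\,(B^La_{L-i}B^{-L})\,T^{-i}.$$
Apply Lemma 2.1 to $T$ and $W_L$, using the second identity in (1). This gives $As=Ts'\sim T=Aw$.

Thus $As\sim Aw\sim B\sim Bs$, and $AB^{-1}=(As)(Bs)^{-1}$ is a commutator. $\square$

### Local square roots

Reversed orbit segments come from local square roots of $f$. Let $M$ be $\mathbb R^n$ or $S^n$, let $f\in G$, and let $x_0,\dots,x_N$ be distinct points with $x_{j+2}=f(x_j)$ for $j\le N-2$.

Choose an orientation-preserving germ $\varphi_0$ from $x_0$ to $x_1$. For $1\le j\le N-1$, let $\varphi_j=f\varphi_{j-1}^{-1}$, which is a germ from $x_j$ to $x_{j+1}$. Suppose that $A$ has germ $\varphi_j$ at $x_j$ for all $j\le N-1$. Then $B=f^{-1}A$ has germ $\varphi_{j-1}^{-1}$ at $x_j$ for $1\le j\le N-1$. So
$$B:\ x_{N-1}\mapsto x_{N-2}\mapsto\dots\mapsto x_0,\qquad A=B^{-1}\text{ near }x_0,\dots,x_{N-2}.\tag{2}$$

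We shall take $A=cDc^{-1}$, where $D$ is a model map with an infinite orbit $e_j=D^je_0$. Fix an orientation-preserving germ $c_0$ from $e_0$ to $x_0$. Then $A$ has the required germs provided that
$$c=\varphi_{j-1}\cdots\varphi_0\,c_0\,D^{-j}\quad\text{near }e_j\qquad(0\le j\le N).\tag{3}$$

## 4. Proof of Theorem A

### Euclidean space

Let $1\ne f\in G=\mathrm{Diff}^r_0(\mathbb R^n)$. By (P), $f^{-1}$ is a product of $k$ commutators in $G(R)$, for some $k\ge1$ and some open ball $R$ centred at $0$. Put $N=3k$.

A periodic homeomorphism of a connected manifold that is the identity on a nonempty open set is trivial (Newman's theorem). So $f$ has infinite order, and there is a point $x_0\in R$ such that $x_0,fx_0,\dots,f^{N+1}x_0$ are distinct.

Choose $x_1\ne x_0$ close to $x_0$. If $n=1$, take it between $x_0$ and $fx_0$. Put $x_{j+2}=fx_j$ and $p=x_{N+1}$. The points $x_0,\dots,x_N,p$ are distinct and lie in $R$. If $n=1$, they form a monotone sequence.

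Let $D$ be the time-one map of the vector field $-\chi(x)x$, where $\chi\ge0$ is smooth and positive exactly on $R$. Choose $e_0\in R\setminus\{0\}$. If $n=1$, choose its sign so that $e_0,\dots,e_N,0$ are ordered like $x_0,\dots,x_N,p$. By (E), some $c\in G(R)$ satisfies (3) and $c(0)=p$.

Put $A=cDc^{-1}$ and $B=f^{-1}A$. Then $Ap=p$ and $Bp=x_{N-1}$. By (2), Proposition 3.1 applies with $l=0$ and gives a ball $W$.

The iterates $A^j$ converge to $p$ uniformly on compact subsets of $R$. So for large $j$, the map $w=A^jf^{-1}A^{-j}$ is a product of $k$ commutators in $G(W)$. Also $Aw\sim Af^{-1}\sim B$. Hence $f=AB^{-1}$ is a commutator.

### Spheres

Let $1\ne f\in G=\mathrm{Diff}^r_0(S^n)$. Take $N=3$ and $D(x)=x/2$. Let $e_0$ be a unit vector, and put $e'=\frac32e_0$.

**Case 1: $f^2\ne1$.** Choose $x_0$ such that $x_0$, $x_2=fx_0$ and $p=f^2x_0$ are distinct. Choose $y\ne x_0$ close to $x_0$, and $x_1\notin\{x_2,fy\}$ close to $x_2$. Put $x_3=fx_1$. Each of the lists
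$$y,\ x_0,\ fy,\ x_1,\ x_2,\ x_3,\ p\qquad\text{and}\qquad e',\ e_0,\ De',\ e_1,\ e_2,\ e_3,\ 0$$
consists of distinct points.

If $n=1$, orient the circle so that $x_0,x_2,p$ are in positive cyclic order. Take $y$ just before $x_0$, and $x_1$ between $fy$ and $x_2$. Then $x_3$ is just before $p$. For the appropriate sign of $e_0$, the two lists have the same cyclic order.

Choose $\theta\in G$ with $\theta(y)=\infty$, and an orientation-preserving germ $c'$ from $e'$ to $y$. By (E), there is $c\in G$ satisfying (3), together with
$$c(0)=p,\qquad c=c'\text{ near }e',\qquad c=f\theta^{-1}D\theta\,c'D^{-1}\text{ near }De'.$$
Put $A=cDc^{-1}$ and $B=f^{-1}A$. Then $Bp=x_2$. By (2), Proposition 3.1 applies with $k=1$ and $l=0$, and gives a ball $W$.

By construction, $B=\theta^{-1}D\theta$ near $y$. So $w_0=D^{-1}\theta B\theta^{-1}$ is the identity near $\infty$, and $w_0\in G(\mathbb R^n)$ by (S). For large $j$,
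$$w=cD^jw_0D^{-j}c^{-1}\in G(W),\qquad Aw\sim Dw_0\sim B.$$
By the Euclidean case, $w$ is a single commutator in $G(W)$. Hence $f$ is a commutator.

**Case 2: $f^2=1$ and $n\ge2$.** Choose $x_0,x_1,y,p$ in four different two-point orbits of $f$. Put $x_2=fx_0$ and $x_3=fx_1$. Choose $c$ as in Case 1, with the extra requirement $c(2e_0)=fp$.

Then $A(fp)=x_0$, so $B$ maps $p\mapsto fp\mapsto x_2\mapsto x_1\mapsto x_0$. Proposition 3.1 applies with $k=l=1$. The rest of Case 1 is unchanged.

**Case 3: $f^2=1$ and $n=1$.** Some lift satisfies $\tilde f^2(x)=x+1$. The diffeomorphism $x\mapsto\frac12(x+\tilde f(x))$ conjugates it to $x\mapsto x+\frac12$. So all such $f$ are conjugate, and one example suffices.

In $\mathrm{SL}_2(\mathbb R)$, let $P=\operatorname{diag}(\lambda,\lambda^{-1})$ and $Q=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Then $\operatorname{tr}[P,Q]=2-(\lambda-\lambda^{-1})^2$, which vanishes for a suitable $\lambda$. For this $\lambda$, the commutator $[P,Q]$ acts on $\mathbb{RP}^1$ with order two. $\square$

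## 5. Confluence of finger moves

From now on $r=\infty$, and $M$ is closed and connected of dimension $n\ge3$. To *perturb* a set is to move it by an element of $G$ close to the identity.

A *$k$-complex* is a subset $X\subset M$ partitioned into finitely many connected embedded submanifolds of dimension at most $k$, called *cells*. We require that the closure of a cell add only points in cells of lower dimension. Let $X^\circ$ be the union of the $k$-cells, and $X'=X\setminus X^\circ$. Then $X$ and $X'$ are compact, and $X^\circ$ is a closed submanifold of $M\setminus X'$.

Let $H(X)$ be the group of time-one maps of time-dependent vector fields that are compactly supported in $M\setminus X'$ and tangent to $X^\circ$. Note that $G(M\setminus X)\subset H(X)$ and $H(gX)=gH(X)g^{-1}$.

In this section, $X$ is an $a$-complex and $Y$ is a $b$-complex, where
$$1\le a,b\le n-2,\qquad a+b\in\{n-1,n\}.$$
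The pair $(X,Y)$ is *clean* if $X'\cap Y=X\cap Y'=\emptyset$. It is *transverse* if, in addition, $X^\circ$ is transverse to $Y^\circ$. In that case $X\cap Y$ is finite, and it is empty when $a+b=n-1$.

**Lemma 5.1.** *Let $(X,Y)$ be transverse. Suppose that $h_1\in H(Y)$ and $h_2\in H(X)$ are generated by vector fields $\xi^1_t,\xi^2_t$ as above that vanish on a neighbourhood of $X\cap Y$. Then $h_1h_2\in G(M\setminus Y)\,G(M\setminus X)$.*

*Proof.* The compact set $Y\cap\operatorname{supp}\xi^1$ misses $X$, and the compact set $X\cap\operatorname{supp}\xi^2$ misses $Y$. Choose cutoff functions $\chi_1,\chi_2$ equal to $1$ near these respective sets, with disjoint supports contained in $M\setminus X$ and $M\setminus Y$ respectively.

Let $k_i$ be the time-one map of $\chi_i\xi^i_t$. Then $k_1\in G(M\setminus X)$ and $k_2\in G(M\setminus Y)$, and they commute.

The fields $\xi^1_t$ and $\chi_1\xi^1_t$ agree near the compact invariant set $Y$. Hence $u=h_1k_1^{-1}\in G(M\setminus Y)$. Likewise $v=k_2^{-1}h_2\in G(M\setminus X)$. Finally, $h_1h_2=(uk_2)(k_1v)$. $\square$

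For $f\in G$, consider the following condition.

> $(*)$ Every $b$-cell of $Y$ contains a point $y$ with $f(y)\notin Y$ and $f^{-1}(y)\notin Y$.

It persists under small perturbations of $Y$.

**Lemma 5.2.** *If $f\ne1$, then $\theta Y$ satisfies $(*)$ for some $\theta\in G(M\setminus Y')$.*

*Proof.* Choose a ball $U$ disjoint from $fU\cup f^{-1}U$, such that all three balls miss $Y'$. Since $M\setminus Y'$ is connected, we can move one point of each $b$-cell into $U$. Call the resulting points $y_i$. Now perturb inside $fU\cup f^{-1}U$ so that the complex misses the finitely many points $f^{\pm1}(y_i)$. $\square$

**Proposition 5.3.** *Let $f_t$ be an isotopy from $1$ to $f$ such that $(f_tX,Y)$ is clean for all $t$. Assume $(*)$. Then there is $c\in G$ such that $(cX,Y)$ is transverse and $f\in H(Y)\,H(cX)$.*

*Proof.* Call $g\in G$ a *position* if $(gX,Y)$ is transverse. Its *class* is the double coset $[g]=H(Y)\,g\,H(X)$, which consists of positions. After perturbing $X$, we may assume that $1$ and $f$ are positions.

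It suffices to find a position $c$ with $[fc]=[c]$, because then $f\in H(Y)\,cH(X)c^{-1}$.

A *finger chart* for a position $g$ is an open set $U$ disjoint from $gX'\cup Y'$, together with a diffeomorphism
$$(U,\ U\cap Y,\ U\cap gX)\cong(\mathbb R^{n-1}\times\mathbb R,\ P\times\{0\},\ Q\times\{1\}),$$
where $P,Q$ are linear subspaces. If $z\in G(U)$ and $zg$ is a position, we write $[g]\to[zg]$ and call this a *move*.

A move can be made from any representative of $[g]$. Indeed, for $hgk$ with $h\in H(Y)$ and $k\in H(X)$, use $hU$ and $hzh^{-1}$.

**Step 1: a move can be made near an arc.** Consider a compact embedded arc from $Y^\circ\setminus gX$ to $gX^\circ\setminus Y$ whose interior misses $gX\cup Y$. Call it a *core* of a move $[g]\to\beta$ if each of its neighbourhoods contains a finger chart for $g$ in which this move can be made.

Put $J=H(Y)\cap H(gX)$. For $h\in J$ we have $[hzh^{-1}g]=[zg]$. So $J$ takes cores of a move to cores of the same move.

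Every move has a core. In its chart, the isotopy of $z$ is supported in a cylinder $U_0=\{|x|<R\}\times(-R,R)$ with $R>1$, and $U_0$ is itself a finger chart. Consider the vector field $(x,y)\mapsto(-x,\eta(y))$, where $\eta$ vanishes on $[0,1]$, is positive below $0$, and is negative above $1$. It is tangent to $P\times\{0\}$ and $Q\times\{1\}$. Cut it off outside $\overline{U_0}$. Its flow lies in $J$ and carries $U_0$ into any neighbourhood of $\{0\}\times[0,1]$. This segment is therefore a core.

**Step 2: a core can avoid obstacles.** Let $Z$ be a compact set contained in a finite union of submanifolds of dimension at most $n-2$. Suppose that $Z$ contains no component of $Y^\circ\setminus gX$ or of $gX^\circ\setminus Y$. We claim that every move from $g$ has a core disjoint from $Z$.

Take any core. Slide each endpoint within its component to a point outside $Z$. This can be done by an element of $J$, using vector fields tangent to the cell and supported away from the other complex and the lower cells. The arc now meets $Z$ only within a compact part of its interior. Since $1+(n-2)<n$, a perturbation in $G(M\setminus(gX\cup Y))\subset J$ removes these intersections.

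**Step 3: confluence.** Suppose that $[g]\to\beta_1$ and $[g]\to\beta_2$. Apply Step 2 to the second move, with $Z$ a core of the first. This is allowed because $n\ge3$.

The two moves can then be made by elements $z_1,z_2$ supported in disjoint finger charts. So $z_1z_2g=z_2z_1g$ is a position, and
$$\beta_1\to[z_1z_2g]\leftarrow\beta_2.$$
Repeatedly completing such squares (the Church–Rosser argument) gives the following. *If two classes are joined by a finite chain of moves and inverse moves, then forward moves take both to a common class.*

**Step 4: a smooth path $g_t$ of positions stays in one class.** Let $\xi_t$ generate $g_t$. We seek a field $\eta_t$ such that

- $\eta_t$ vanishes near $Y'$ and is tangent to $Y^\circ$;
- $\eta_t-\xi_t$ vanishes near $g_tX'$ and is tangent to $g_tX^\circ$.

These conditions are convex, and they can be met locally in $M\times[0,1]$. Away from $Y$, take $\xi_t$. Away from $g_tX$, take $0$. Near an intersection point, transversality gives coordinates, depending smoothly on $t$, in which $Y$ and $g_tX$ are fixed planes. There, take the velocity field of these coordinates. A partition of unity now gives $\eta_t$.

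Let $h_t$ be its flow. Then $h_t\in H(Y)$. The isotopy $g_t^{-1}h_tg_0$ is generated by $(g_t^{-1})_*(\eta_t-\xi_t)$, so it lies in $H(X)$. Hence $[g_t]=[g_0]$.

**Step 5: $[1]$ and $[f]$ are joined by moves and inverse moves.** By cleanness, all intersections of $f_tX$ with $Y$ come from compact parts of $X^\circ$ and $Y^\circ$. Make the isotopy generic relative to its endpoints, keeping it clean.

By transversality, $f_t$ is then a position except at finitely many times. At each exceptional time $t_0$ there is one nontransverse point $q$. It is a simple crossing if $a+b=n-1$, and a birth or death of two intersection points if $a+b=n$.

In the latter case, the Morse lemma with parameters gives coordinates $(s,u,v,w)\in\mathbb R\times\mathbb R^{a-1}\times\mathbb R^{b-1}\times\mathbb R$, depending smoothly on $t$ and centred at $q$ for $t=t_0$, in which
$$Y=\{u=0,\ w=0\},\qquad f_tX=\{v=0,\ w=s^2+\mu(t)\}.$$
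Here $\mu$ has a simple zero at $t_0$. For a crossing the same formulas hold, with $s$ omitted and $(u,v)\in\mathbb R^a\times\mathbb R^b$.

Fix a small $\delta>0$. Take $t_1,t_2$ close to $t_0$ and on opposite sides of it, with $\mu(t_1)>0$. In the coordinates at time $t_1$, the cylinder
$$U=\{|(s,u,v)|<\delta,\ |w|<\delta\}$$
is a finger chart for $f_{t_1}$. To see this, reparametrize each $w$-interval onto $\mathbb R$, sending $0$ to $0$ and $s^2+\mu(t_1)$ to $1$, and stretch the base radially.

Let $\xi_t$ generate $f_t$. Fix a cutoff $\chi$ equal to $1$ near $q$, whose support lies in $U$ for all $t_1$ close to $t_0$. For $0\le\lambda\le1$, let $z_\lambda$ be the flow of $(\chi+\lambda(1-\chi))\xi_t$ from time $t_1$ to time $t_2$. Then $z_0\in G(U)$ and $z_1f_{t_1}=f_{t_2}$.

If $t_1,t_2$ are close enough to $t_0$, every $z_\lambda f_{t_1}$ is a position. Indeed, in a fixed neighbourhood of $q$, its image of $X$ coincides with $f_{t_2}X$. Elsewhere, transversality holds because $z_\lambda f_{t_1}$ is $C^1$-close to $f_{t_0}$. By Step 4,
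$$[f_{t_1}]\to[z_0f_{t_1}]=[f_{t_2}].$$
Between exceptional times the class is constant, again by Step 4.

**Step 6: the classes $[c]$ and $[fc]$ can be moved independently.** Suppose that $c$ and $fc$ are positions, and that $[c]\to\beta$. We apply Step 2 with $g=c$ and $Z=f^{-1}Y$.

The set $Z\cap cX$ is finite, so $Z$ contains no component of $cX^\circ\setminus Y$. Each component of $Y^\circ\setminus cX$ is a whole cell minus finitely many points, because intersections occur only when $a+b=n$, and then $b\ge2$. Since $Z$ is closed, $(*)$ shows that it contains no such component.

So $\beta=[zc]$ for some $z\in G(M\setminus f^{-1}Y)$. As $fzf^{-1}\in G(M\setminus Y)\subset H(Y)$, we have $[fzc]=[fc]$. Thus replacing $c$ by $zc$ changes $[c]$ to $\beta$ and preserves $[fc]$.

Similarly, suppose that $[fc]\to\beta$. Step 2 with $g=fc$ and $Z=fY$ gives $\beta=[zfc]$ with $z\in G(M\setminus fY)$. Replacing $c$ by $(f^{-1}zf)c$ changes $[fc]$ to $\beta$ and preserves $[c]$.

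**Conclusion.** By Steps 3 and 5, two sequences of moves take $[1]$ and $[f]$ to a common class. Start with $c=1$, and use Step 6 to carry out first one sequence and then the other. At the end, $[c]=[fc]$. $\square$

## 6. Factorization into portable diffeomorphisms

Put $m=\lfloor n/2\rfloor$ and $d=n-m-1\le m$. Fix a self-indexing Morse function on $M$ with a Morse–Smale negative gradient flow. If possible, choose it without critical points of index $n/2$.

Let $X_k$ be the union of the unstable manifolds of the critical points of index at most $k$. Let $K_k$ be the union of the stable manifolds of the other critical points. We use the following standard properties.

- $X_k$ is a $k$-complex and $K_k$ is an $(n-k-1)$-complex. They are disjoint and invariant under the flow.
- The forward flow carries any compact subset of $M\setminus K_k$ into any neighbourhood of $X_k$.
- The backward flow carries any compact subset of $M\setminus X_k$ into any neighbourhood of $K_k$.

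A *copy* of a complex is its image under an element of $G$. Adapting a term from [BIP], call $u\in G$ *portable* if $u\in G(M\setminus X)$ for some copy $X$ of $X_m$. This membership persists under small perturbations of $X$.

**Proposition 6.1.** *Every $f\in G$ is a product of three portable elements. Two suffice under the hypotheses of Theorem B(2).*

*Proof.* Assume $f\ne1$, and choose an isotopy $f_t$ from $1$ to $f$. By Lemma 5.2, some copy $Y_0$ of $X_m$ satisfies $(*)$.

The tracks $\bigcup_tf_t^{-1}Y_0'$ and $\bigcup_tf_t^{-1}Y_0$ have dimensions at most $m$ and $m+1$. Since $d+m=n-1$, a generic copy $S$ of $X_d$ misses the first track, and $S'$ misses the second. So $(f_tS,Y_0)$ is clean for all $t$. Proposition 5.3 and Lemma 5.1 give
$$f=uv,\qquad u\in G(M\setminus Y_0),\quad v\in G(M\setminus cS).$$
Under the hypotheses of Theorem B(2) we have $X_d=X_m$, and we are done.

Now let $n=2m$, and assume $v\ne1$. Here $d=m-1$, so $cS=X'$ for a copy $X$ of $X_m$. There is an isotopy $v_t$ from $1$ to $v$ that is the identity on a neighbourhood $O$ of $X'$.

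Apply Lemma 5.2 to $v$ and $X$, and then perturb. This gives a copy $Y$ of $X_m$ that satisfies $(*)$ for $v$, with $Y'\subset O$ and $(X,Y)$ clean. Since $v_t$ fixes $X'\cup Y'$ pointwise, $(v_tX,Y)$ is clean for all $t$. Proposition 5.3 gives a copy $\tilde X$ of $X_m$ transverse to $Y$, and
$$v=h_1h_2,\qquad h_1\in H(Y),\quad h_2\in H(\tilde X).$$

It remains to deal with the finite set $F=\tilde X\cap Y$. Let $\Gamma_i$ be the track of $F$ under the isotopy defining $h_i$. It is a finite union of compact smooth curves. Cut off the generating field outside a given neighbourhood of $\Gamma_i$, leaving it unchanged near $\Gamma_i$, and let $z_i$ be the resulting time-one map. Then $h_i=z_ih_i'$, where the isotopy of $h_i'$ lies in the same group $H(\cdot)$ as that of $h_i$ and is the identity near $F$.

We choose the cutoffs in order, using $m+1<n$.

1. Perturb $Y_0$ off $\Gamma_1$, keeping $u\in G(M\setminus Y_0)$. Choose $z_1\in G(M\setminus Y_0)$. This determines $h_1'$.
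2. Perturb $Y_0$ off $h_1'(\Gamma_2)$, keeping $uz_1\in G(M\setminus Y_0)$. Choose $z_2$ so that $h_1'z_2h_1'^{-1}\in G(M\setminus Y_0)$.

Then
$$f=\big(u\,z_1\,h_1'z_2h_1'^{-1}\big)\,(h_1'h_2').$$
The first factor is portable. By Lemma 5.1, the second is a product of two portable elements. $\square$

## 7. Proof of Theorem B

For a copy $X=gX_m$, write $X^-=gX_d\subset X$.

**Lemma 7.1.** *Let $C\subset M\setminus X$ be compact, and let $O$ be an open neighbourhood of $X^-$. There is $T\in G(M\setminus X)$ with $T^jC\subset O\setminus C$ for all $j\ge1$. In particular, the sets $T^jC$, $j\ge0$, are pairwise disjoint.*

*Proof.* We may assume that $X=X_m$ and $O\cap C=\emptyset$. The complexes $K_m$ and $K_d$ have dimensions at most $d$ and $m$, and $d+m<n$. So we can perturb $K_m$ off $K_d$ within $M\setminus X$, and then flow it into $O$. After a cutoff, this gives $\gamma\in G(M\setminus X)$ with $\gamma K_m\subset O\setminus X$.

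Let $E\subset O\setminus X$ be a compact neighbourhood of $\gamma K_m$. The backward flow, cut off near $X$, gives $\psi\in G(M\setminus X)$ with $\psi(C\cup E)\subset\gamma^{-1}E$. Then $T=\gamma\psi$ maps $C\cup E$ into $E$. $\square$

Part (a) of the next lemma is a standard displacement argument; compare [BIP, T1].

**Lemma 7.2.** *Let $V$ be open with $\overline V\subset M\setminus X$, and let $O$ be an open neighbourhood of $X^-$.*

*(a) There are $t_1,\dots,t_6\in G$ such that every $g\in G(V)$ has the form $\prod_{j=1}^6c_jt_jc_j^{-1}$ with $c_j\in G$.*

*(b) There is $e\in G(O\setminus\overline V)$ such that $ge$ is a commutator for every $g\in G(V)$.*

*Proof.* Put $V_0=V$. For $i=1,2$, apply Lemma 7.1 to $\overline{V_{i-1}}$ to obtain $T_i$. Then choose an open set $V_i\supset V_{i-1}$ with $\overline{V_i}\subset M\setminus X$ and $T_i\in G(V_i)$.

By (P), write $g=\prod_{i=1}^N[\alpha_i,\beta_i]$ in $G(V)$. Put $\alpha=\prod_iT_1^i\alpha_iT_1^{-i}$ and $\beta=\prod_iT_1^i\beta_iT_1^{-i}$. Lemma 2.1, with $a_0=g$ and $a_i=[\alpha_i,\beta_i]^{-1}$, gives
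$$g=[T_1^{-1},h]\,[\alpha,\beta],\qquad h,\alpha,\beta\in G(V_1).$$
Since $T_2\alpha^{-1}T_2^{-1}$ commutes with $\alpha$ and $\beta$,
$$[\alpha,\beta]=[[\alpha,T_2],\beta].\tag{4}$$
The right side is a product of conjugates of $T_2,T_2^{-1},T_2,T_2^{-1}$, in that order. This proves (a), with
$$(t_1,\dots,t_6)=(T_1^{-1},T_1,T_2,T_2^{-1},T_2,T_2^{-1})$$
and with all $c_j,t_j\in G(V_2)$.

For (b), apply Lemma 7.1 to $\overline{V_2}$ to obtain $T$. Put
$$e=\prod_{j=1}^6T^jt_j^{-1}T^{-j}\in G(O\setminus\overline V),$$
which does not depend on $g$. Conjugating $ge$ by $\prod_{j=1}^6T^jc_jT^{-j}$ gives
$$g\prod_{j=1}^6T^j\,(c_jt_jc_j^{-1})^{-1}\,T^{-j}.$$
This is a commutator by (a) and Lemma 2.1. $\square$

**Proof of Theorem B(1) and (2).** By Proposition 6.1, $f=u_1\cdots u_q$, where $q=3$ for (1) and $q=2$ for (2). Here $u_i\in G(M\setminus Y_i)$ for copies $Y_i$ of $X_m$.

Since $d+m<n$, we may perturb so that $Y_i^-\cap Y_j=\emptyset$ for $i\ne j$. Choose open neighbourhoods $O_i$ of $Y_i^-$ whose closures miss $Y_j$ for $j\ne i$. Then choose open sets $V_i$ such that
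$$\overline{V_i}\subset M\setminus Y_i,\qquad u_i\in G(V_i),\qquad O_j\subset V_i\ \text{ for }j\ne i.$$

Lemma 7.2(b) gives elements $e_i\in G(O_i\setminus\overline{V_i})$. Each $e_i$ commutes with $G(V_i)$ and lies in $G(V_j)$ for $j\ne i$. For $q=3$,
$$f=(u_1e_2^{-1}e_1)\,(e_1^{-1}e_2u_2e_3^{-1})\,(e_3u_3).$$
The $i$th bracket lies in $G(V_i)\,e_i$, so it is a commutator. For $q=2$, use the same formula with $e_3=u_3=1$. $\square$

**Proof of Theorem B(3).** Fix an open neighbourhood $V$ of $K_m$ whose closure misses $X_m$. By the backward flow, every portable element is conjugate into $G(V)$. By Proposition 6.1 and Lemma 7.2(a), every $f\in G$ is therefore a product of at most $18$ conjugates of the fixed elements $t_1,\dots,t_6$. So every conjugation-invariant norm $\nu$ is bounded by $18\max_j\nu(t_j)$.

By the fragmentation lemma and (P), there is $N$ such that each $t_j$ is a product of at most $N$ commutators $[\alpha,\beta]$, each with $\alpha,\beta$ supported in a common embedded closed ball. If $g\ne1$, some conjugate of $g$ moves that ball off itself. As in (4), $[\alpha,\beta]$ is then a product of four conjugates of $g^{\pm1}$. Hence every $f$ is a product of at most $72N$ conjugates of $g^{\pm1}$. $\square$
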